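\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Oc}{\mathscr O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Gc}{\mathcal G}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\cf}{\mathfrak c}
\newcommand{\df}{\mathfrak d}
\newcommand{\ef}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
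\newcommand{\mf}{\mathfrak m}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
\newcommand{\rf}{\mathfrak r}
\newcommand{\Af}{\mathfrak A}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\one}{\mathbf 1}

\title{\large Diagonal restriction of Eisenstein series and Duke's theorem in higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real field of fixed degree $N\ge 3$ and large discriminant $D$, with no small subfield. We prove that the diagonal restriction of a weight one Hilbert Eisenstein series of bounded level differs from an elliptic Eisenstein series by $O(\sqrt D(\log D)^{-1/(33N)})$, uniformly in the Hecke character $\psi$. The value $L(\psi,0)$ has size $\sqrt D$ up to powers of $\log\log D$. We thus obtain an asymptotic formula for the intersection numbers of twisted torus cycles with the special cycles of Kudla and Millson. It is an analogue, in every degree, of the homological form of Duke's theorem. The only information on zeros that we use is the recently announced zero-free half-plane for Hecke $L$-functions.
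\end{abstract}

\tableofcontents

\section{Introduction}

Two exact formulas lie behind this paper. Darmon, Pozzi and Vonk \cite{DPV} restricted a weight one Eisenstein series over a real quadratic field to the diagonal, and recognized its Fourier coefficients as intersection numbers of geodesics on a modular curve. Branchereau \cite{Bra} extended this to a totally real field $F$ of any degree $N$. He attached to a totally odd Hecke character $\psi$ a cycle $C\otimes\psi$ in a locally symmetric space for $\SO(N,N)$. Up to normalization, the diagonal restriction is then
\begin{equation}\label{genseries}
\text{(an $L$-value at $0$)}+\sum_{n>0}\bigl\langle C_n(\varphi),C\otimes\psi\bigr\rangle e^{2\pi in\tau},
\end{equation}
where the $C_n(\varphi)$ are the special cycles of Kudla and Millson \cite{KM}. The space and the special cycles do not depend on $F$. So one can ask where the cycle $C\otimes\psi$ goes when the discriminant $D$ of $F$ tends to infinity.

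For $N=2$ the answer is known. The Eisenstein part of \eqref{genseries} is governed by $L(\psi,0)$, which has size about $\sqrt D$. The cuspidal part consists of periods along closed geodesics. It is smaller by a power of $D$, by Duke's theorem \cite{Duke} and its extension to class group characters \cite{HM,Popa}. Nordentoft \cite{Nor} gave this a homological form: the closed geodesics attached to suitable subgroups of the narrow class group concentrate around the Eisenstein line in the homology of the modular curve. We prove that the cuspidal part of \eqref{genseries} is of lower order in every degree $N\geq3$.

\paragraph{The diagonal restriction.} Let $\Oc$ be the ring of integers of $F$ and $\df$ its different. The lattice $L=\df^{-1}\oplus\Oc$ with the form $\Tr(xx')$ is the even unimodular lattice of signature $(N,N)$. Fix a level $m\ge1$. Let $\psi$ be a totally odd Hecke character of finite order whose conductor divides $m$. Let $\varphi$ be a function on $L/mL$, regarded as a Schwartz function on $\A_{F,f}^2$ with support in $\widehat L$. For totally positive $\nu$ and $n\geq 1$ put
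\begin{equation}\label{coeffs}
c(\nu)=\int_{\A_{F,f}^\times}\varphi(t^{-1}\nu,t)\,\psi(t)\,d^\times t,\qquad a_n=\sum_{\substack{\nu\in\df^{-1},\ \nu\gg0\\ \Tr\nu=n}}c(\nu),
\end{equation}
where $\widehat\Oc^\times$ has volume one. With the appropriate constant term $a_0$, the series
\[
E(\tau)=a_0+\sum_{n\ge1}a_ne^{2\pi in\tau}
\]
is the diagonal restriction of a Hilbert Eisenstein series of parallel weight one. It has weight $N$ and level $\Gamma_1(m^2)$. If $\varphi$ vanishes on one of the two coordinate lines, the main theorem of \cite{Bra} states that
\begin{equation}\label{inter}
a_n=\kappa_0\bigl\langle C_n(\varphi),C\otimes\psi\bigr\rangle\qquad(n\geq 1).
\end{equation}
The normalizing factor $\kappa_0$ does not depend on $n$, and $|\kappa_0|^{\pm1}$ is bounded in terms of $N$ and $m$. We write $E=E^\Eis+E^\cusp$, where $E^\Eis$ is the elliptic Eisenstein series that has the same constant terms as $E$ at all cusps.

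\paragraph{Limitations of the known methods.} For $N\ge3$ no formula of Waldspurger type for $E^\cusp$ is known, so subconvexity does not bound it. (In higher weight, Bogo and Li \cite{BL} give a different expression for the cuspidal part.) The packets of torus orbits underlying $C\otimes\psi$ equidistribute for cubic fields, by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}. Recent preprints treat prime degrees and primitive quartic fields \cite{OA1,OA2}. These theorems are qualitative and concern bounded test functions. Here the test function is unbounded at the cusps, and the packet is twisted by a character of arbitrary order. We also need a rate, since $L(\psi,0)$ may be of smaller order than the volume of the packet.

\paragraph{The main result.} Fix $0<\eta\le1$. We assume that
\begin{equation}\label{subfield}
\text{every subfield $F'\neq\Q$ of $F$ has discriminant at least $D^\eta$.}
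\end{equation}
This is automatic if $F$ has no intermediate subfield, for example if $N$ is prime or if the Galois group is $S_N$. Fix a norm on the finite-dimensional space $M_N(\Gamma_1(m^2))$.

\begin{thm*}[Theorem \ref{main}]
Let $N\ge3$ and $\delta=1/(33N)$. For all $F$ of degree $N$ satisfying \eqref{subfield}, all $\psi$ as above and all $\varphi$ with $|\varphi|\le1$, we have
\[
\|E^\cusp\|\ll_{N,m,\eta}\frac{\sqrt D}{(\log D)^{\delta}}.
\]
\end{thm*}

In comparison, $|L(\psi,0)|\gg\sqrt D(\log\log D)^{-2N}$. By \eqref{inter}, the intersection numbers of $C\otimes\psi$ with the special cycles are therefore the Fourier coefficients of an Eisenstein series, up to an error $o(|L(\psi,0)|)$.

In Section \ref{classical} we make this explicit. At level one we obtain an asymptotic formula for the weight one analogue of Siegel's sums \cite{Sie}, namely $\sum_{\Tr\nu=n}\sum_{\af\mid\nu\df}\psi(\af)$. For quadratic $\psi$, we find that the unimodular lattices with complex multiplication by one large CM field satisfy Siegel's mean value formula asymptotically. We also bound the diagonal restrictions that come from non-split tori.

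\paragraph{A zero-free half-plane.} We need prime ideals of norm below $D$ to be well distributed. For this we quote the zero-free half-plane for Hecke $L$-functions, announced by OpenAI over $\Q$ and $\Q(\sqrt{-3})$ \cite{OA3} and by Liu over number fields \cite{Liu}; see also \cite{CW}. It is stated as Theorem \ref{zerofree}. These are recent preprints, and we use their result as a black box. A reader who prefers not to rely on them should read Theorem \ref{zerofree} as a hypothesis, weaker than the generalized Riemann hypothesis. For the main theorem it is needed only for $\zeta_F(s)$ and $L(\psi,s)$.

The result is weaker than its quadratic model in two respects. We save a power of $\log D$ and not of $D$. We also test $C\otimes\psi$ against the special cycles, and not against every cohomology class.

\paragraph{A borderline divisor problem.} The coefficient $a_n$ is a divisor sum over about $\sqrt D$ ideals $\nu\df$ of norm about $D$. The hyperbola method therefore needs moduli as large as the number of terms. The proof has three steps.
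\begin{enumerate}
\item We bound the error in counting the $\nu$ of trace $n$ with $\af\mid\nu\df$ by the number of very short vectors of trace \emph{zero} in $\af\df^{-1}$. Summing over $\af$ gives the level of distribution $\sqrt D(\log D)^{-\gamma}$ for any $\gamma>0$, in every degree (Proposition \ref{level}).
\item The remaining divisors have norm close to $\sqrt D$. Few $\nu$ have such a divisor, and for these we use the oscillation of $\psi$ (Proposition \ref{middle}).
\item The main terms satisfy a Hecke relation of Eisenstein type (Lemma \ref{hecke}). So we can bound $E^\cusp$ without evaluating them.
\end{enumerate}
The second step is Hooley's method \cite{Hoo1,Hoo2}, in the form developed by de la Bret\`eche and Tenenbaum for Ch\^atelet surfaces \cite{BT1,BT2}. The first is inspired by Daniel's treatment of binary quartic forms \cite{Dan}. Those papers fix a form and let its variables grow. Here the region is fixed and the field varies, so we prove the required estimates uniformly in $F$.

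\section{Preliminaries}

\paragraph{Conventions.} Throughout, $N\ge3$, $m$ and $\eta$ are fixed, and $F$, $\psi$, $\varphi$ are as in the theorem. Implied constants may depend on $N,m,\eta$ and on the auxiliary parameters $\varepsilon,A,T,k$, but never on $F$, $\psi$ or $\varphi$. In an exponent $O(\varepsilon)$ the implied constant is absolute. We may assume that $D$ is large, and we set
\[
\Lc=\log D,\qquad \ell=\log\log D,\qquad \beta=\frac{\eta}{3N^2}.
\]
Ideals are non-zero and integral unless we say otherwise. We write $d(\af)$ for the number of divisors of $\af$, and $e(\af)$ for the largest positive integer dividing $\af$. There are at most $d_N(n)$ ideals of norm $n$, and $d(\af)\ll\N\af^\varepsilon$.

\paragraph{Eisenstein series.} The Hilbert Eisenstein series attached to $\psi$ and to the partial Fourier transform of $\varphi$ is holomorphic at $s=0$. Up to a constant factor, its non-constant Fourier coefficients are the $c(\nu)$ of \eqref{coeffs}. This goes back to Hecke; see \cite[\S3]{Shi}, and \cite{Bra} for the adelic form. The construction is equivariant for the Weil representation. Since $\varphi$ is supported on $\widehat L$ and invariant under $m\widehat L$, it is fixed by the closure of $\Gamma_1(m^2)$ in $\SL_2(\widehat\Z)$. Hence $E\in M_N(\Gamma_1(m^2))$. We will use that the finite part of $\psi$ is trivial on totally positive elements of $F$.

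\paragraph{Lattice points.} Let $\Lambda$ be a lattice in a Euclidean space of dimension $r$, with successive minima $\mu_1\le\dots\le\mu_r$. Put
\[
R(\Lambda)=\sum_{j=0}^{r-1}(\mu_1\cdots\mu_j)^{-1}.
\]

\begin{lem}\label{lattice}
\begin{enumerate}
\item If $B$ is convex of diameter at most $T$, then $\#(B\cap\Lambda)=\vol(B)/\operatorname{covol}(\Lambda)+O_{r,T}(R(\Lambda))$.
\item For every $K\ge1$ we have $R(\Lambda)\ll_r K^{r-1}\,\#\{x\in\Lambda:|x|\le1/K\}$.
\end{enumerate}
\end{lem}

\begin{proof}
In the coordinates given by a reduced basis of $\Lambda$, the set $B$ is convex and lies in a box with sides $O(T/\mu_i)$. Its projections to coordinate subspaces of dimension $j$ have volume $O((\mu_1\cdots\mu_j)^{-1})$. So the first claim is Davenport's lemma \cite{Dav}.

For the second, take independent vectors $v_i\in\Lambda$ of length $\mu_i$. The vectors $\sum_{i\le j}k_iv_i$ with $|k_i|\le(rK\mu_i)^{-1}$ have length at most $1/K$. There are at least $(rK)^{-j}(\mu_1\cdots\mu_j)^{-1}$ of them.
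\end{proof}

\paragraph{Elements of given trace.} Identify $F\otimes\R$ with $\R^N$, and let $W_n$ be the hyperplane $\Tr x=n$. We give $W_n$ the measure $dx_1\cdots dx_{N-1}$. For an ideal $\af$ and an integer $n\ge 0$, set
\[
\Lambda(\af)=\af\df^{-1}\cap W_0,\qquad S_n(\af)=\af\df^{-1}\cap W_n,\qquad R(\af)=R(\Lambda(\af)).
\]
The lattice $\af\df^{-1}$ has covolume $\N\af/\sqrt D$, and its image under the trace is $e(\af)\Z$. Hence $\Lambda(\af)$ has covolume $\N\af/(e(\af)\sqrt D)$. The set $S_n(\af)$ is a coset of $\Lambda(\af)$ if $e(\af)\mid n$, and is empty otherwise. We put $g_n(\af)=e(\af)/\N\af$ in the first case and $g_n(\af)=0$ in the second. The function $g_n$ is multiplicative on ideals of coprime norms.

\begin{lem}\label{slice}
Let $B\subset W_n$ be convex of diameter at most $T$. For every ideal $\af$ we have
\[
\#(B\cap S_n(\af))=g_n(\af)\vol(B)\sqrt D+O(R(\af)),\qquad R(\af)\ll D^{1/2-3\beta}.
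\]
\end{lem}

\begin{proof}
The formula is Lemma \ref{lattice}. Since $\Lambda(\af)\subset\Lambda(\Oc)$, we have $R(\af)\le R(\Oc)$.

The dual of $\Lambda(\Oc)$ is the orthogonal projection of $\Oc$ to $W_0$. Let $\alpha\in\Oc\setminus\Z$ have degree $s$ and projection $\alpha_0$. Two conjugates of $\alpha$ differ by at most $2|\alpha_0|$. So \eqref{subfield} gives $D^\eta\le(2|\alpha_0|)^{s(s-1)}$, and $|\alpha_0|\gg D^{3\beta}$. By Mahler's transference theorem, the last minimum of $\Lambda(\Oc)$ satisfies $\mu_{N-1}\ll D^{-3\beta}$. By Minkowski's second theorem, for $j\le N-2$,
\[
(\mu_1\cdots\mu_j)^{-1}\ll\sqrt D\,\mu_{j+1}\cdots\mu_{N-1}\ll D^{1/2-3\beta}.\qedhere
\]
\end{proof}

\paragraph{Prime ideals.} We now state the quoted result on zeros.

\begin{thm}[{\cite{Liu}, after \cite{OA3}}]\label{zerofree}
There is an absolute constant $\theta\in[1/2,1)$ such that no $L$-function of a finite order Hecke character of a number field vanishes in $\re(s)>\theta$.
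\end{thm}

Put $y=\exp(\ell^2)$ and $z=D^{1/\ell^3}$. Let $\Pc$ be the set of prime ideals $\pf$ of residue degree one with $y<\N\pf\le z$. These are prime to $m$. We write $\omega(\af)$ for the number of primes \emph{of $\Pc$} that divide $\af$.

\begin{lem}\label{primes}
There is a constant $c>0$ such that, for $\chi\in\{1,\psi\}$ and $y\le x\le x'$,
\begin{equation}\label{pnt}
\sum_{\substack{x<\N\pf\le x'\\ \pf\text{ of degree one}}}\frac{\chi(\pf)}{\N\pf}=\one_{\chi=1}\log\frac{\log x'}{\log x}+O(x^{-c}).
\end{equation}
Moreover
\begin{equation}\label{mertens}
\sum_{\pf\in\Pc}\frac1{\N\pf}=\ell+O(\log\ell),\qquad\sum_{\pf\notin\Pc,\ \N\pf\le D}\frac1{\N\pf}\ll\log\ell,
\end{equation}
and
\begin{equation}\label{Lvalue}
\sqrt D\,\ell^{-2N}\ll|L(\psi,0)|\ll\sqrt D\,\ell^{2N}.
\end{equation}
\end{lem}

\begin{proof}
The character $\psi$ is non-trivial because it is odd. Theorem \ref{zerofree} and the explicit formula \cite[Chapter 5]{IK} give
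\[
\sum_{\N\pf\le x}\chi(\pf)\log\N\pf=\one_{\chi=1}\,x+O\bigl(x^\theta\log^2(xD)\bigr).
\]
The primes of higher degree contribute $O(\sqrt x)$, and $\log D\ll x^\varepsilon$ for $x\ge y$. Partial summation gives \eqref{pnt}, and hence the first part of \eqref{mertens}. The second part follows from Mertens' theorem, since at most $N$ primes lie above each rational prime.

By \eqref{pnt} we have $|\log L(\psi,1)|\le N\sum_{p\le y}1/p+O(1)=2N\log\ell+O(1)$. The functional equation gives $|L(\psi,0)|\asymp\sqrt D\,|L(\psi,1)|$, and \eqref{Lvalue} follows.
\end{proof}

For $\lambda>0$ put $Q(\lambda)=\lambda\log\lambda-\lambda+1$. We will use the values
\begin{equation}\label{Qvalues}
Q(2/3)=0.0630\ldots>\frac1{16},\qquad Q(4/3)=0.0502\ldots>\frac1{20}.
\end{equation}

\begin{lem}\label{ideals}
Let $D^{1/4}\le Z\le D$. There are $O(Z\Lc^\varepsilon)$ ideals of norm at most $Z$. Among them, $O(Z\Lc^{-1/16})$ satisfy $\omega(\af)\le2\ell/3$.
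\end{lem}

\begin{proof}
For $0<\lambda\le1$, the function $f(n)=\sum_{\N\af=n}\lambda^{\omega(\af)}$ is multiplicative and $0\le f\le d_N$. The Halberstam--Richert inequality \cite[Theorem 01]{HT} and \eqref{mertens} give
\[
\sum_{n\le Z}f(n)\ll\frac Z{\log Z}\exp\Bigl(\sum_{p\le Z}\frac{f(p)}p\Bigr)\ll Z\Lc^{\lambda-1}\ell^{O(1)}.
\]
For the first claim take $\lambda=1$. For the second take $\lambda=2/3$, multiply by $\lambda^{-\lambda\ell}$ and use \eqref{Qvalues}.
\end{proof}

\section{Divisors of the elements of given trace}\label{divisors}

In this section we fix $T\geq 1$ and a small $\varepsilon>0$. We let $0\le n\le T$ be an integer, and $B$ a convex subset of $W_n$ contained in the ball $|x|\le T$. A sum over $\nu\in B$ runs over the non-zero elements of $B\cap\df^{-1}$. For these we have $\N(\nu\df)\ll D$.

\paragraph{Regular elements.} Write $\nu\df=\nf(\nu)\rf(\nu)$, where $\nf(\nu)$ is composed of primes of $\Pc$ and $\rf(\nu)$ has no prime factor in $\Pc$. We call $\nu$ \emph{regular} if
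\[
\nf(\nu)\text{ is squarefree},\qquad e(\nf(\nu))=1,\qquad\omega(\nf(\nu))\le\ell^2,\qquad d(\rf(\nu))\le\Lc^\varepsilon.
\]

\begin{lem}\label{regular}
For all $k,A\ge1$ we have
\[
\sum_{\nu\in B}d(\nu\df)^k\ll\sqrt D\,\Lc^{O_k(1)},\qquad\sum_{\substack{\nu\in B\\ \text{not regular}}}d(\nu\df)\ll\sqrt D\,\Lc^{-A}.
\]
\end{lem}

\begin{proof}
We use Landreau's device \cite{Lan}. An ideal $\cf$ of norm $O(D)$ is a product of $O(1)$ ideals, each of which is prime or has norm at most $D^\beta$. To see this, remove the primes of norm greater than $D^{\beta/2}$, and group the others greedily. Since $d$ is submultiplicative, there is a $k'\ll k$ such that
\[
d(\cf)^k\ll\sum_{\ef\mid\cf,\ \N\ef\le D^\beta}d(\ef)^{k'}.
\]
Take $\cf=\nu\df$ or $\cf=\rf(\nu)$, and sum over $\nu$ with Lemma \ref{slice}. The error terms contribute $O(D^{1/2-\beta})$. In the main terms write $\ef=e\ef'$ with $e=e(\ef)$. They contribute
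\[
\ll\sqrt D\sum_{e\ge1}\frac{d(e\Oc)^{k'}}{e^{N-1}}\sum_{\ef'}\frac{d(\ef')^{k'}}{\N\ef'}\ll\sqrt D\exp\Bigl(2^{k'}\sum_\pf\frac1{\N\pf}\Bigr),
\]
where the sum over $e$ converges because $N\ge3$. Here $\pf$ runs over the primes of norm at most $D$, and avoids $\Pc$ if $\cf=\rf(\nu)$. By \eqref{mertens} we obtain the first claim, and also
\begin{equation}\label{rest}
\sum_{\nu\in B}d(\rf(\nu))^k\ll\sqrt D\,\ell^{O_k(1)}.
\end{equation}

We now count the $\nu$ that are not regular. If one of the first two conditions fails, then $\nu\df$ is divisible by $\pf^2$ for some $\pf\in\Pc$, or by a rational prime $p$ with $y<p\le z$. We have $g_n(\pf^2)=\N\pf^{-2}$ and $g_n(p\Oc)\le p^{-2}$. By Lemma \ref{slice}, there are $O(\sqrt D/y+zD^{1/2-3\beta})$ such $\nu$. If the third condition fails then $d(\nu\df)>2^{\ell^2}$, which happens for $O(\sqrt D\Lc^{O(1)}2^{-\ell^2})$ elements. By \eqref{rest}, the fourth fails for $O(\sqrt D\ell^{O_k(1)}\Lc^{-k\varepsilon})$ elements, for every $k$. So the number of irregular $\nu$ is $O(\sqrt D\Lc^{-A})$ for every $A$. The second claim follows by Cauchy--Schwarz.
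\end{proof}

\paragraph{A sieve bound.} From now on $\nf$ denotes a squarefree product of primes of $\Pc$. The following is an inequality of Nair--Tenenbaum type \cite{NT}, uniform in $F$.

\begin{prop}\label{transfer}
If $0\le G(\nf)\le d(\nf)^2$ for all $\nf$, then
\[
\sum_{\substack{\nu\in B\\ \text{regular}}}G(\nf(\nu))\ll\vol(B)\sqrt D\,\Lc^{-1+\varepsilon}\sum_\nf\frac{G(\nf)}{\N\nf}+D^{1/2-\beta/2}.
\]
\end{prop}

\begin{proof}
Fix $\nf$ with $e(\nf)=1$ and $\omega(\nf)\le\ell^2$. We sift $B\cap S_n(\nf)$ by the rational primes $p\nmid\N\nf$ with $y<p\le z$. An element $\nu$ is removed at $p$ if some prime of $\Pc$ above $p$ divides $\nu\df$. Every $\nu$ with $\nf(\nu)=\nf$ survives.

Let $s$ be a squarefree product of such primes $p$. By inclusion-exclusion over the primes above each $p$, and by Lemma \ref{slice}, the number of elements removed at every $p\mid s$ is
\[
\varrho(s)\frac{\vol(B)\sqrt D}{\N\nf}+O\bigl(d(s)^ND^{1/2-3\beta}\bigr).
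\]
The density $\varrho$ is multiplicative, and $\varrho(p)=r(p)/p+O(p^{-2})$, where $r(p)\le N$ is the number of primes of $\Pc$ above $p$. So the sieve has bounded dimension. The fundamental lemma \cite[Lemma 6.3]{IK}, with level $D^\beta$, bounds the number of survivors by
\[
\ll\frac{\vol(B)\sqrt D}{\N\nf}\prod_{\substack{y<p\le z\\ p\nmid\N\nf}}(1-\varrho(p))+D^{1/2-\beta}.
\]
At most $\ell^2$ primes divide $\N\nf$, and they exceed $y$. So the product is $O(\Lc^{-1+\varepsilon})$ by \eqref{mertens}. Now multiply by $G(\nf)$ and sum over $\nf$. Since $\N\nf\le z^{\ell^2}=D^{1/\ell}$, the remainders add up to $O(D^{1/2-\beta/2})$.
\end{proof}

\paragraph{Hooley's function.} For $\chi\in\{1,\psi\}$ and $u\in\R$, put
\[
\Delta_\chi(\nf,u)=\sum_{\substack{\af\mid\nf\\ u<\log\N\af\le u+1}}\chi(\af).
\]
Set $f_1=\Delta_1$ and $f_\psi=|\Delta_\psi|^2$. For an integer $k\ge1$, let $X_{\chi,k}(\nf)$ be the norm of $f_\chi(\nf,\cdot)$ in $L^k(\R)$. For $\pf\nmid\nf$ we have
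\begin{equation}\label{recursion}
\Delta_\chi(\nf\pf,u)=\Delta_\chi(\nf,u)+\chi(\pf)\Delta_\chi(\nf,u-\log\N\pf).
\end{equation}
Hence $X_{\chi,k}(\nf\pf)\le4X_{\chi,k}(\nf)$, and $X_{\chi,k}(\nf)\le d(\nf)^2$. The next proof adapts the induction on moments of \cite{HT,BT1}.

\begin{prop}\label{hooley}
For $\chi\in\{1,\psi\}$ and $k\ge2$ we have
\[
\sum_\nf\frac{X_{\chi,k}(\nf)}{\N\nf}\ll\Lc^{1+2/k}.
\]
\end{prop}

\begin{proof}
We drop $\chi$ from the notation and write $M_j=X_j^j=\int f^j$. Let $h>0$ be small in terms of $k$. Put $x_i=y^{\exp(ih)}$, and let $\Pc_i$ be the set of primes of degree one with $x_i<\N\pf\le x_{i+1}$. By \eqref{pnt},
\[
\sum_{\pf\in\Pc_i}\frac1{\N\pf}=h+O(x_i^{-c}).
\]
More generally, if $g$ is a compactly supported step function of total variation $V(g)$, then
\begin{equation}\label{step}
\sum_{\pf\in\Pc_i}\frac{\chi(\pf)g(\log\N\pf)}{\N\pf}=\one_{\chi=1}\int_{\log x_i}^{\log x_{i+1}}g(s)\frac{ds}s+O\bigl(x_i^{-c}V(g)\bigr).
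\end{equation}

Let $\nf$ be a squarefree product of primes of $\Pc_0\cup\dots\cup\Pc_{i-1}$, and let $\pf\in\Pc_i$. Put $a=\Delta(\nf,u)$ and $b=\Delta(\nf,u-\log\N\pf)$. If $\chi=1$, then
\[
(a+b)^k\le a^k+b^k+O(a^{k-1}b+ab^{k-1}).
\]
If $\chi=\psi$, then
\begin{align*}
|a+\psi(\pf)b|^{2k}\le{}&|a|^{2k}+|b|^{2k}+2k\re\bigl(\psi(\pf)\bar ab\bigr)\bigl(|a|^{2k-2}+|b|^{2k-2}\bigr)\\
&+O\bigl(|a|^{2k-2}|b|^2+|a|^2|b|^{2k-2}\bigr).
\end{align*}
Divide by $\N\pf$, sum over $\pf\in\Pc_i$ using \eqref{step}, and integrate over $u$. The function $\Delta(\nf,\cdot)$ is bounded by $d(\nf)$, has at most $2d(\nf)$ jumps, and has support of measure at most $d(\nf)$. The terms containing $\psi(\pf)$ contribute only to the error. In both cases \eqref{recursion} gives
\begin{equation}\label{moment}
\sum_{\pf\in\Pc_i}\frac{M_k(\nf\pf)}{\N\pf}\le2hM_k(\nf)+O\Bigl(\frac{M_{k-1}(\nf)M_1(\nf)}{\log x_i}+\frac{d(\nf)^{3k}}{x_i^c}\Bigr).
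\end{equation}
By H\"older's inequality, $M_{k-1}\le M_k^{(k-2)/(k-1)}M_1^{1/(k-1)}$. By Young's inequality, the first error term in \eqref{moment} is then at most $\frac12hM_k+O(M_1^k(\log x_i)^{1-k})$. We apply H\"older's inequality to the sum over $\pf$, and obtain for large $D$
\begin{equation}\label{Xk}
\sum_{\pf\in\Pc_i}\frac{X_k(\nf\pf)}{\N\pf}\le3^{1/k}hX_k(\nf)+O\Bigl(\frac{X_1(\nf)}{(\log x_i)^{1-1/k}}+\frac{d(\nf)^3}{x_i^{c/k}}\Bigr).
\end{equation}
For $X_1$ there is no cross term if $\chi=1$, and the only cross term is $2\re(\psi(\pf)\bar ab)$ if $\chi=\psi$. Therefore
\begin{equation}\label{X1}
\sum_{\pf\in\Pc_i}\frac{X_1(\nf\pf)}{\N\pf}\le2hX_1(\nf)+O\bigl(x_i^{-c}d(\nf)^3\bigr).
\end{equation}

Let $\Sigma_j(i)$ be the sum of $X_j(\nf)/\N\nf$ over all squarefree products $\nf$ of primes of $\Pc_0\cup\dots\cup\Pc_{i-1}$. The ideals with at least two prime factors in $\Pc_i$ contribute at most $Ch^2\Sigma_j(i)$ to $\Sigma_j(i+1)$, with $C$ absolute. Also $\sum d(\nf)^3/\N\nf\ll(\log x_i)^8$, so the terms containing $d(\nf)^3$ add up to $O(1)$. From \eqref{X1} we get
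\[
\Sigma_1(i+1)\le(1+2h+Ch^2)\Sigma_1(i)+O(1).
\]
For small $h$ this gives $\Sigma_1(i)\ll e^{(2+1/k)ih}$. Since $\log x_i\ge e^{ih}$, \eqref{Xk} now gives
\[
\Sigma_k(i+1)\le(1+3^{1/k}h+Ch^2)\Sigma_k(i)+O\bigl(e^{(1+2/k)ih}\bigr).
\]
We have $3^{1/k}<1+2/k$. So $\Sigma_k(i)\ll e^{(1+2/k)ih}$ for small $h$. Take the least $i$ with $x_i\ge z$. Then $e^{ih}\ll\Lc$, and the proposition follows.
\end{proof}

Fix an integer $k\ge2/\varepsilon$ and write $X_\chi=X_{\chi,k}$. Propositions \ref{transfer} and \ref{hooley} give
\begin{equation}\label{meanX}
\sum_{\substack{\nu\in B\\ \text{regular}}}X_\chi(\nf(\nu))\ll\vol(B)\sqrt D\,\Lc^{2\varepsilon}+D^{1/2-\beta/2}\qquad(\chi=1,\psi).
\end{equation}

\paragraph{The level of distribution.} We can now bound the error terms $R(\af)$ on average.

\begin{prop}\label{level}
Let $\Ac$ be a set of ideals whose norms lie in an interval $(Z/e,Z]$. If $\#\Ac\le\rho\sqrt D$ with $0<\rho\le1$, then
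\[
\sum_{\af\in\Ac}R(\af)\ll\sqrt D\,\Lc^{3\varepsilon}\bigl(\rho^{1/(N-1)}+\Lc^{-2}\bigr).
\]
\end{prop}

\begin{proof}
Put $K=\min(\rho^{-1/(N-1)},\Lc^2)$, and let $B$ be the ball $|x|\le1/K$ in $W_0$. Apply Lemma \ref{lattice}(2), separate the zero vector, and interchange the sums. This gives
\[
\sum_{\af\in\Ac}R(\af)\ll K^{N-2}\Bigl(\#\Ac+\sum_{\nu\in B}\#\{\af\in\Ac:\af\mid\nu\df\}\Bigr).
\]
For $v\in[u-1,u]$ we have $\Delta_1(\nf,u)\le\Delta_1(\nf,v)+\Delta_1(\nf,v+1)$. Integrating over $v$ gives $\Delta_1(\nf,u)\le2X_{1,k}(\nf)$ for all $u$. So for regular $\nu$, at most $2\Lc^\varepsilon X_{1,k}(\nf(\nu))$ elements of $\Ac$ divide $\nu\df$. We have $\vol(B)\asymp K^{1-N}\geq\Lc^{-2N}$. By \eqref{meanX}, and by Lemma \ref{regular} with $A=2N$, the sum over $\nu$ is $O(K^{1-N}\sqrt D\Lc^{3\varepsilon})$. Since $\rho\le K^{1-N}$, the total is $O(K^{-1}\sqrt D\Lc^{3\varepsilon})$.
\end{proof}

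\section{Asymptotics of the intersection numbers with $C\otimes\psi$}

\paragraph{Three ranges of divisors.} Let $1\le n\le T$. Let $B_n$ be the simplex of totally positive points of $W_n$. Its volume is $n^{N-1}/(N-1)!$. Put $\gamma=1/32$, and let $Y$ satisfy
\begin{equation}\label{Yrange}
T^{-N}\sqrt D\,\Lc^{-\gamma}\le Y\le\sqrt D\,\Lc^{-\gamma}.
\end{equation}
Define $U(x)=1$ for $x\le1$, $U(x)=1-\log x$ for $1\le x\le e$, and $U(x)=0$ for $x\ge e$.

For a finite id\`ele $t$, let $\af$ be the ideal it generates and put $\bfr=\nu\df\af^{-1}$. The integrand in \eqref{coeffs} vanishes unless $\af$ and $\bfr$ are both integral. We insert into it the decomposition
\begin{equation}\label{partition}
1=U(\N\af/Y)+U(\N\bfr/Y)+w_\nu(\log\N\af),
\end{equation}
which defines $w_\nu$. This splits $a_n$ as $a_n^{(1)}+a_n^{(2)}+a_n^{(3)}$. A direct computation gives
\begin{equation}\label{w}
w_\nu(u)=\int_{\log Y}^{\log\N(\nu\df)-\log Y-1}\one_{v<u\le v+1}\,dv,
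\end{equation}
where the integral is oriented. In particular $|w_\nu|\le1$.

The first two parts are of the same kind. Let $\partial$ be a finite id\`ele generating $\df$, and put $\varphi'(x,x')=\varphi(\partial^{-1}x',\partial x)$. This is again a function on $L/mL$. The substitution $t\mapsto\partial\nu t^{-1}$ gives
\begin{equation}\label{symmetry}
a_n^{(2)}(\varphi,\psi)=\psi(\partial)\,a_n^{(1)}(\varphi',\psi^{-1}).
\end{equation}

\paragraph{The small divisors.} Let $t\in\widehat\Oc$ be a finite id\`ele. The function $\nu\mapsto\varphi(t^{-1}\nu,t)$ on $S_n(\af)$ is invariant under translation by $m\Lambda(\af)$. Let $\sigma(t,n)$ be $e(\af)$ times its mean value. We set $\sigma(t,n)=0$ if $t\notin\widehat\Oc$ or if $S_n(\af)$ is empty. Define
\[
M^{(1)}(n,Y)=\frac{n^{N-1}\sqrt D}{(N-1)!}\int_{\A_{F,f}^\times}\sigma(t,n)\,\psi(t)\,\frac{U(\N\af/Y)}{\N\af}\,d^\times t.
\]
Let $M^{(2)}(n,Y)$ be $\psi(\partial)$ times the same expression for $(\varphi',\psi^{-1})$, and put $M=M^{(1)}+M^{(2)}$.

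\begin{prop}\label{outer}
We have
\[
a_n^{(1)}+a_n^{(2)}=M(n,Y)+O\bigl(\sqrt D\,\Lc^{-\gamma/(N-1)+O(\varepsilon)}\bigr).
\]
\end{prop}

\begin{proof}
By \eqref{symmetry} it suffices to treat $a_n^{(1)}$. Fix $t$, and apply Lemma \ref{lattice}(1) to each coset of $m\Lambda(\af)$ in $S_n(\af)$. This gives
\[
\sum_{\nu\in B_n}\varphi(t^{-1}\nu,t)=\sigma(t,n)\frac{\vol(B_n)\sqrt D}{\N\af}+O(R(\af)).
\]
Hence $a_n^{(1)}-M^{(1)}(n,Y)\ll\sum_{\N\af\le eY}R(\af)$. Split this sum into $O(\Lc)$ ranges $(Z/e,Z]$ with $Z=e^{1-j}Y$ and $j\geq 0$. By Lemma \ref{ideals}, each range contains $O((Z+D^{1/4})\Lc^\varepsilon)$ ideals. For $\varepsilon<\gamma$ this is less than $\sqrt D$. Apply Proposition \ref{level} to each range and sum the geometric series.
\end{proof}

\begin{lem}\label{hecke}
If $q\equiv1\pmod m$ is a prime not dividing $n$, then
\[
M(qn,Y)=q^{N-1}M(n,Y)+M(n,q^{-N}Y).
\]
\end{lem}

\begin{proof}
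It suffices to treat $M^{(1)}$. We claim that
\begin{equation}\label{local}
\sigma(t,qn)=\sigma(t,n)+q\,\sigma(t/q,n).
\end{equation}
We may assume that $t\in\widehat\Oc$.

Suppose first that $q\nmid e(\af)$. Then $\sigma(t/q,n)=0$. Multiplication by $q$ is a bijection from $S_n(\af)/m\Lambda(\af)$ to $S_{qn}(\af)/m\Lambda(\af)$. It preserves $\varphi(t^{-1}\nu,t)$, because $q\equiv1\pmod m$. So $\sigma(t,qn)=\sigma(t,n)$.

Suppose next that $q\mid e(\af)$. Then $S_n(\af)$ is empty. We have $S_{qn}(\af)=qS_n(q^{-1}\af)$ and $e(\af)=qe(q^{-1}\af)$. Moreover $\varphi(t^{-1}q\nu,t)=\varphi((t/q)^{-1}\nu,t/q)$, because $t\equiv t/q\pmod{m\widehat\Oc}$. So $\sigma(t,qn)=q\sigma(t/q,n)$. This proves \eqref{local}.

Insert \eqref{local} into the definition of $M^{(1)}(qn,Y)$. In the second term replace $t$ by $qt$. This leaves $\psi(t)$ unchanged and multiplies $\N\af$ by $q^N$, which gives the lemma.
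\end{proof}

\paragraph{The middle divisors.}

\begin{prop}\label{middle}
We have $a_n^{(3)}\ll\sqrt D\,\Lc^{-\gamma/N+O(\varepsilon)}$.
\end{prop}

\begin{proof}
Write $a_n^{(3)}=\sum_{\nu\in B_n}c^{(3)}(\nu)$. Then $|c^{(3)}(\nu)|\le d(\nu\df)$. If $\N\nu\le s$, then some coordinate of $\nu$ is at most $s^{1/N}$. So Lemma \ref{slice} gives
\begin{equation}\label{boundary}
\#\{\nu\in B_n\cap\df^{-1}:\N\nu\le s\}\ll s^{1/N}\sqrt D+D^{1/2-3\beta}.
\end{equation}
Choose $A$ large. By \eqref{boundary}, Lemma \ref{regular} and Cauchy--Schwarz, the $\nu$ that are not regular or have $\N\nu\le\Lc^{-A}$ contribute $O(\sqrt D/\Lc)$. We discard them.

For the remaining $\nu$, write $\nf=\nf(\nu)$ and $\rf=\rf(\nu)$. The ideal $\nf$ is prime to $m\rf$, and $\varphi$ is the characteristic function of the lattice at the primes dividing $\nf$. We separate the components of $t$ at these primes and get
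\[
c^{(3)}(\nu)=\sum_{\ef\mid\rf}\xi_\nu(\ef)\sum_{\af\mid\nf}\psi(\af)\,w_\nu(\log\N\af+\log\N\ef),\qquad|\xi_\nu(\ef)|\le1.
\]
By \eqref{w}, the inner sum is an integral of $\Delta_\psi(\nf,\cdot)$ over an interval. This interval has length $O(\ell)$, since $\Lc^{-A}<\N\nu\ll1$. By H\"older's inequality, $c^{(3)}(\nu)\ll\Lc^\varepsilon\ell\,X_\psi(\nf)^{1/2}$. So \eqref{meanX} gives, for the sum over the remaining $\nu$,
\begin{equation}\label{meansquare}
\sum_\nu|c^{(3)}(\nu)|^2\ll\sqrt D\,\Lc^{O(\varepsilon)}.
\end{equation}
We divide these $\nu$ into three classes.

\emph{The $\nu$ with $\N(\nu\df)<eY^2$.} They have $\N\nu\ll\Lc^{-2\gamma}$. By \eqref{boundary}, their number is $O(\sqrt D\Lc^{-2\gamma/N})$. By \eqref{meansquare} and Cauchy--Schwarz, they contribute $O(\sqrt D\Lc^{-\gamma/N+O(\varepsilon)})$.

\emph{The $\nu$ with $\omega(\nf(\nu))>4\ell/3$.} Apply Proposition \ref{transfer} to $G(\nf)=(4/3)^{\omega(\nf)}$. By \eqref{mertens}, their number is $O(\sqrt D\Lc^{-Q(4/3)+O(\varepsilon)})$. By \eqref{meansquare}, \eqref{Qvalues} and Cauchy--Schwarz, they contribute $O(\sqrt D\Lc^{-1/40+O(\varepsilon)})$.

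\emph{The other $\nu$.} For these the integral \eqref{w} is positively oriented. So $w_\nu(\log\N\af)\ne0$ forces $\N\af\ge Y$ and $\N\bfr\ge Y$. Both norms are then $O(D/Y)=O(\sqrt D\Lc^\gamma)$. Since $\nf(\nu)$ is squarefree, $\omega(\af)+\omega(\bfr)\le4\ell/3$. Hence $\af$ or $\bfr$ belongs to
\[
\Ac=\bigl\{\cf:\ Y\le\N\cf\ll\sqrt D\,\Lc^\gamma,\ \ \omega(\cf)\le2\ell/3\bigr\}.
\]
We have $g_n(\cf)\le n/\N\cf$. By Lemma \ref{slice}, the contribution of this class is at most
\[
2\sum_{\cf\in\Ac}\#(B_n\cap S_n(\cf))\ll\sum_{\cf\in\Ac}\frac{\sqrt D}{\N\cf}+\sum_{\cf\in\Ac}R(\cf).
\]
Split $\Ac$ into $O(\ell)$ ranges $(Z/e,Z]$. By Lemma \ref{ideals}, each contains $O(Z\Lc^{-1/16})$ ideals. So the first sum is $O(\sqrt D\,\ell\,\Lc^{-1/16})$. In the second sum we apply Proposition \ref{level} with $\rho\ll\Lc^{\gamma-1/16}=\Lc^{-\gamma}$, and obtain $O(\sqrt D\Lc^{-\gamma/(N-1)+O(\varepsilon)})$.

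The smallest of the savings in the exponent is $\gamma/N$.
\end{proof}

\paragraph{The cuspidal part.}

\begin{thm}\label{main}
Let $N\ge3$ and $\delta=1/(33N)$. Let $F$ be a totally real field of degree $N$ satisfying \eqref{subfield}. Let $\psi$ be a totally odd Hecke character of finite order and of conductor dividing $m$, and let $\varphi$ be a function on $L/mL$ with $|\varphi|\le1$. Then
\[
\|E^\cusp\|\ll_{N,m,\eta}\sqrt D\,(\log D)^{-\delta}.
\]
Consequently, uniformly in $n\ge1$,
\begin{equation}\label{uniform}
a_n=a_n(E^\Eis)+O_{N,m,\eta}\bigl(d(n)\,n^{(N-1)/2}\sqrt D\,(\log D)^{-\delta}\bigr).
\end{equation}
If $\varphi$ vanishes on a coordinate line, the left-hand side is $\kappa_0\langle C_n(\varphi),C\otimes\psi\rangle$.
\end{thm}

\begin{proof}
Choose $n_0$ such that a cusp form of weight $N$ on $\Gamma_1(m^2)$ is determined by its first $n_0$ coefficients. Choose a prime $q>n_0$ with $q\equiv1\pmod{m^2}$, and put $T=qn_0$. These choices depend only on $N$ and $m$.

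Take $\varepsilon$ small in terms of $N$. By Propositions \ref{outer} and \ref{middle},
\[
a_n=M(n,Y)+O(\sqrt D\,\Lc^{-\delta})
\]
for all $n\le T$ and all $Y$ satisfying \eqref{Yrange}. Both $Y=\sqrt D\Lc^{-\gamma}$ and $q^{-N}Y$ satisfy \eqref{Yrange}. So Lemma \ref{hecke} gives
\[
a_{qn}-(1+q^{N-1})a_n\ll\sqrt D\,\Lc^{-\delta}\qquad(1\le n\le n_0).
\]
The left-hand side is the $n$-th coefficient of $(T_q-1-q^{N-1})E$, where $T_q$ is the Hecke operator.

On the Eisenstein space, $T_q$ is diagonalizable with eigenvalues $\chi_1(q)+\chi_2(q)q^{N-1}$, where $\chi_1,\chi_2$ are Dirichlet characters modulo $m^2$. Hence $T_q-1-q^{N-1}$ annihilates $E^\Eis$, and
\[
\|(T_q-1-q^{N-1})E^\cusp\|\ll\sqrt D\,\Lc^{-\delta}.
\]
On cusp forms, Deligne's bound \cite{Del} shows that the eigenvalues of $T_q$ have modulus at most $2q^{(N-1)/2}<1+q^{N-1}$. So $T_q-1-q^{N-1}$ is invertible there, which proves the first claim. Deligne's bound applied to a fixed basis of cusp forms gives \eqref{uniform}. The last claim is \eqref{inter}.
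\end{proof}

\begin{rmk}
We expect that a condition such as \eqref{subfield} cannot be avoided. If $F$ contains a fixed field $F'\ne\Q$, the restriction to the diagonal factors through Hilbert modular forms over $F'$. The natural limit is then the restriction of an Eisenstein series over $F'$, which in general has a cuspidal part.
\end{rmk}

\section{Classical formulation}\label{classical}

We keep the assumptions $N\ge3$ and \eqref{subfield}. The constant terms used below are those of \cite[Proposition 2.1]{DDP}.

\subsection{Stabilized Eisenstein series}

Let $\ff$ be the conductor of $\psi$, and let $\mf\ne\Oc$ be an ideal with $\ff\mid\mf\mid m$. For $(x,x')\in\widehat L$, put $\varphi(x,x')=\prod_{\pf\mid\mf}\psi_\pf(x'_\pf)^{-1}$ if $x'$ is a unit at every prime dividing $\mf$, and $\varphi(x,x')=0$ otherwise. This function vanishes on the line $x'=0$, so \eqref{inter} applies. We find
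\[
E(\tau)=2^{-N}L^{\mf}(\psi,0)+\sum_{n\ge1}\Bigl(\sum_{\substack{\nu\in\df^{-1},\ \nu\gg0\\ \Tr\nu=n}}\ \sum_{\substack{\af\mid\nu\df\\ (\af,\mf)=1}}\psi(\af)\Bigr)e^{2\pi in\tau},
\]
where $L^\mf$ is the $L$-function without its Euler factors at $\mf$. For unramified $\psi$ and $\mf=(p)$, this is the analogue of the $p$-stabilized series of \cite{DPV}.

\begin{cor}
Suppose that $\ff\ne\Oc$, and take $\mf=\ff$. Then
\[
\frac{\|E^\cusp\|}{\|E\|}\ll\frac{(\log\log D)^{2N}}{(\log D)^{\delta}}.
\]
So the line spanned by the generating series \eqref{genseries} approaches the Eisenstein subspace, uniformly in $\psi$.
\end{cor}

\begin{proof}
We have $\|E\|\gg|a_0|=2^{-N}|L(\psi,0)|$. Now apply Theorem \ref{main} and \eqref{Lvalue}.
\end{proof}

The same proof applies to any $\mf$, as long as the removed factors $1-\psi(\pf)$ stay away from zero.

\subsection{Siegel's sums in weight one}

Suppose that $\psi$ is unramified at all finite places. Then $N$ is even. Take $m=1$ and $\varphi=\one_{\widehat L}$. We have
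\[
c(\nu)=\sum_{\af\mid\nu\df}\psi(\af),\qquad a_0=2^{-N}\bigl(L(\psi,0)+\psi(\df)L(\psi^{-1},0)\bigr).
\]
The Eisenstein space of level one is spanned by
\[
E_N(\tau)=1+\frac{2}{\zeta(1-N)}\sum_{n\geq 1}\sigma_{N-1}(n)e^{2\pi in\tau}.
\]
Hence $E^\Eis=a_0E_N$, and \eqref{uniform} takes the following form.

\begin{cor}\label{siegel}
Uniformly in $n\ge1$ and in the totally odd narrow class character $\psi$,
\[
\sum_{\substack{\nu\in\df^{-1},\ \nu\gg0\\ \Tr\nu=n}}\ \sum_{\af\mid\nu\df}\psi(\af)=\frac{L(\psi,0)+\psi(\df)L(\psi^{-1},0)}{2^{N-1}\zeta(1-N)}\,\sigma_{N-1}(n)+O\Bigl(\frac{d(n)\,n^{(N-1)/2}\sqrt D}{(\log D)^{\delta}}\Bigr).
\]
\end{cor}

\subsection{Lattices with complex multiplication}

Suppose that $4\mid N$, and let $K/F$ be a CM extension that is unramified at all finite places. Consider pairs $(\Af,\alpha)$, where $\Af$ is a fractional ideal of $K$, $\alpha\in F$ is totally positive, and $\alpha\N_{K/F}\Af=\df^{-1}$. With the quadratic form $\Tr_{F/\Q}(\alpha x\bar x)$, the ideal $\Af$ is an even unimodular positive definite lattice of rank $2N$. Let $\Gc_K$ be the finite set of such pairs, up to the equivalence $(\Af,\alpha)\sim(b\Af,\alpha/(b\bar b))$ for $b\in K^\times$. For $\Lambda\in\Gc_K$, let $r_\Lambda(n)$ be the number of vectors on which the form takes the value $n$.

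\begin{cor}\label{cm}
The set $\Gc_K$ is not empty, and
\[
\frac1{\#\Gc_K}\sum_{\Lambda\in\Gc_K}r_\Lambda(n)=\frac{2\sigma_{N-1}(n)}{\zeta(1-N)}+O\Bigl(d(n)\,n^{(N-1)/2}\frac{(\log\log D)^{2N}}{(\log D)^{\delta}}\Bigr).
\]
\end{cor}

The main term is Siegel's weighted average over \emph{all} even unimodular lattices of rank $2N$.

\begin{proof}
Let $\psi$ be the quadratic character of $K/F$. Its root number is $i^{-N}\psi(\df)$, and it equals $1$ because $L(\psi,s)=\zeta_K(s)/\zeta_F(s)$. Hence $\psi(\df)=1$ and $a_0=2^{1-N}L(\psi,0)$.

The coefficient $c(\nu)$ counts the integral ideals of $K$ of relative norm $\nu\df$. Send a triple $(\Af,\alpha,x)$, with $x\in\Af$ and $\alpha x\bar x=\nu$, to $x\Af^{-1}$. This is a bijection from equivalence classes of triples to those ideals, with inverse $\mathfrak B\mapsto(\mathfrak B^{-1},\nu,1)$. The automorphism group of a pair is the group of roots of unity in $K$. It has order $w$, say, and acts freely on non-zero vectors. Therefore
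\[
\sum_{\Lambda\in\Gc_K}r_\Lambda(n)=wa_n\qquad(n\ge1).
\]
Both sides are the coefficients of modular forms of weight $N>0$, so the constant terms also agree. Thus $\#\Gc_K=wa_0\ne0$. Now apply Corollary \ref{siegel} and \eqref{Lvalue}.
\end{proof}

For example, $2/\zeta(1-N)<2$ when $N\ge20$, and roots come in pairs. So for such $N$ and large $D$, a positive proportion of the lattices in $\Gc_K$ have no roots.

\subsection{Non-split tori}

One can replace $F^2$ by a quadratic field extension $K/F$. The Kudla--Millson lifts of the resulting tori are again diagonal restrictions of weight one forms \cite{Bra2}, and these forms are now dihedral cusp forms in general. For them Proposition \ref{transfer} suffices, because one can take absolute values as in Holowinsky's work \cite{Hol}.

Let $\xi$ be a finite order Hecke character of $K$ that differs from its conjugate $\xi'$ over $F$. Suppose that the conductor of $\xi$ and the discriminant of $K/F$ divide $m$. The coefficients of the associated cusp form are $\lambda(\cf)=\sum_{\N_{K/F}\Af=\cf}\xi(\Af)$.

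\begin{prop}
For $1\le n\le T$ we have
\[
\sum_{\substack{\nu\in\df^{-1},\ \nu\gg0\\ \Tr\nu=n}}|\lambda(\nu\df)|\ll\sqrt D\,(\log D)^{-1/4}.
\]
\end{prop}

\begin{proof}
The function $\lambda$ is multiplicative and $|\lambda|\le d$. If $\pf\in\Pc$ is inert in $K$, then $\lambda(\pf)=0$. If $\pf$ splits and $\mathfrak P$ lies above it, then $|\lambda(\pf)|^2=2+2\re(\xi/\xi')(\mathfrak P)$. The proof of Lemma \ref{primes} applies to the field $K$ and to the characters $1$ and $\xi/\xi'$. It gives
\[
\sum_{\pf\in\Pc\text{ split}}\frac1{\N\pf}=\frac\ell2+O(\log\ell),\qquad\sum_{\pf\in\Pc}\frac{|\lambda(\pf)|^2}{\N\pf}=\ell+O(\log\ell).
\]
By Cauchy--Schwarz, $\sum_{\pf\in\Pc}|\lambda(\pf)|/\N\pf\le\ell/\sqrt2+O(\log\ell)$. Lemma \ref{regular} and Proposition \ref{transfer}, with $G=|\lambda|$, now bound the sum by $O(\sqrt D\Lc^{-1+1/\sqrt2+O(\varepsilon)})$. Finally $1-1/\sqrt2>1/4$.
\end{proof}

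\end{document}
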